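\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1in]{geometry}

\newcommand{\DC}{\mathbb{C}}
\newcommand{\DZ}{\mathbb{Z}}
\newcommand{\DQ}{\mathbb{Q}}
\newcommand{\DP}{\mathbb{P}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\dd}{\mathrm{d}}
\newcommand*\circled[1]{\tikz[baseline=(c.base)]{\node[shape=circle,draw,inner sep=2pt] (c) {#1};}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{calabi}{Calabi Problem}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On $K$-stability of nodal prime Fano threefolds}
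\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all factorial nodal prime Fano threefolds of genus at most $10$ are $K$-semistable, and we determine which of them are $K$-polystable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent We work over $\DC$. A variety is \emph{nodal} if its singularities, if any, are isolated ordinary double points. It is \emph{factorial} if all its Weil divisors are Cartier. A nodal Fano threefold $X$ is \emph{prime} if $\mathrm{Pic}(X)=\DZ K_X$, and its genus $g$ is defined by $(-K_X)^3=2g-2$.

The book \cite{Book} asks for the $K$-polystable members of each of the $105$ families of smooth Fano threefolds. This question is usually treated one family at a time, as Denisova did for Family 3.12 in \cite{Den}. The $K$-moduli spaces also contain singular threefolds. The simplest singular ones that occur as outputs of the Minimal Model Program are factorial and nodal, which leads to the following problem.

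\begin{calabi}
Determine which factorial nodal prime Fano threefolds are $K$-polystable.
\end{calabi}

\noindent Smooth prime Fano threefolds of genus at most $9$ were treated by Abban and Zhuang \cite{AZ22,AZ23}; see \cite[Problem 10]{XZ}. Less is known in the singular case. De Fernex \cite{dF} proved that nodal hypersurfaces of index one are $K$-stable in dimension at least $5$. Singular hyperelliptic threefolds are studied in \cite{Hyp}. In genus $12$, general one-nodal threefolds are $K$-polystable by Denisova and Kaloghiros \cite{DK}, and they give the boundary divisors of the $K$-moduli stack by Kaloghiros, Liu, Petracci and Zhao \cite{KLPZ}.

We solve the problem in the nine families with $2\le g\le 10$, with no assumption of generality or symmetry. The answer uses the Mukai models recalled in Theorem~\ref{thm:models}.
\begin{itemize}
\item If $g=9$, then $X$ is cut out in $\mathrm{LGr}(3,W)$ by three linear forms, where $W$ is a symplectic space of dimension $6$. These forms are primitive elements of $\Lambda^3W$. We call $X$ \emph{parabolic} if there is an isotropic plane $P\subset W$ such that all three lie in $P\wedge P^\perp\wedge W$.
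\item If $g=10$, then $X$ is cut out in the adjoint variety of $\mathrm{G}_2$ by two linear forms, which are elements of $\mathfrak g_2$. We call $X$ \emph{parabolic} if both lie in a conjugate of $\mathfrak b\oplus\mathfrak g_{-\rho_2}$, where $\mathfrak b$ is the standard Borel subalgebra and $\rho_2$ is the long simple root.
\end{itemize}

\begin{main}
Let $X$ be a factorial nodal prime Fano threefold of genus $g\le 10$. Then $X$ is $K$-stable unless $g\in\{9,10\}$ and $X$ is parabolic. In the latter case $X$ is singular and $K$-semistable, and it is not $K$-polystable.
\end{main}

\noindent By \cite{Ber,LTW,LXZ}, such a threefold carries a weak K\"ahler--Einstein metric exactly when it is not parabolic. The main step of the proof works in every dimension $n\ge3$ and does not use factoriality.

\begin{theorem}\label{thm:descent}
Let $Y$ be a smooth Fano variety, and let $H$ be an ample divisor such that $-K_Y\sim(1+d_1+\dots+d_s)H$ for positive integers $d_j$. Let $X\subset Y$ be a nodal complete intersection of members of $|d_1H|,\dots,|d_sH|$ with $\dim X\ge 3$. If $Y$ is $K$-semistable, then so is $X$.
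\end{theorem}

\begin{corollary}\label{cor:main}
The following statements hold with no factoriality assumption.
\begin{enumerate}
\item Every nodal Fano complete intersection of index one and dimension at least $3$ in a projective space is $K$-stable.
\item Every nodal threefold that is a complete intersection of one of the types in Theorem~\ref{thm:models}(b) is $K$-semistable. It is $K$-stable if $g\le 8$ and it contains no plane.
\item The following threefolds are $K$-semistable whenever they are nodal: half-anticanonical divisors in $\DP^1\times V$, where $V$ is a smooth $K$-semistable Fano threefold of even index; divisors of degree $(2,2)$ in $\DP^2\times\DP^2$; intersections of three divisors of degree $(1,1)$ in $\DP^3\times\DP^3$; intersections of two divisors of degree $(1,1)$ in the product of $\DP^2$ and a smooth quadric threefold.
\end{enumerate}
\end{corollary}

\noindent Theorem~\ref{thm:descent} fails if one allows a single singular point of type $A_2$; see Remark~\ref{rem:sharp}. We do not treat genus $12$, or non-factorial prime threefolds that lack the models of Theorem~\ref{thm:models}.

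\subsection{Plan of the paper}
Section 2 collects the known results that we need. In Section 3 we study valuations on nodal complete intersections and prove Theorem~\ref{thm:descent}. In Section 4 we prove Corollary~\ref{cor:main} and the Main Theorem.

\subsection{Plan of the proof}
Apart from some double covers, $X$ is a complete intersection $\{f_1=\dots=f_s=0\}$ in a homogeneous space $Y$. The Abban--Zhuang method \cite{AZ22}, which is used in \cite{Book,Den}, estimates the invariant $\beta(v)$ of a valuation $v$ on $X$ by passing to subvarieties of $X$. We pass to $Y$ instead.
\begin{enumerate}
\item[\circled{1}] The derivatives $\partial h/\partial f_j$ of a section $h$ on $Y$ are defined only locally, and they have poles at the nodes. We show that they are well approximated by global sections (Lemma~\ref{lem:derivative}).
\item[\circled{2}] We extend $v$ to valuations $w_t$ on $Y$. By \circled{1}, the graded ring of $w_t$ is a polynomial ring over that of $v$ once $t>A_X(v)$ (Lemma~\ref{lem:split}).
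\item[\circled{3}] For $t=A_X(v)$ we find that $\beta(w_t)$ is a positive multiple of $\beta(v)$ (Theorem~\ref{thm:extension}). Hence $X$ is $K$-semistable.
\item[\circled{4}] If $\beta(v)=0$, then this valuation comes from a one-parameter subgroup acting on $Y$. A computation with weights shows that $X$ is parabolic (Lemmas~\ref{lem:adapted}--\ref{lem:mukai}).
\item[\circled{5}] A parabolic threefold contains a line through a node, and a weighted blowup of this line violates $K$-polystability (Lemmas~\ref{lem:line} and~\ref{lem:notpoly}).
\end{enumerate}
Step \circled{1} builds on the known principle that the derivatives of a function lie in its multiplier ideals with exponent less than one; see \cite[\S4]{ELSV}. Step \circled{2} is in the spirit of Zariski's lemma that a derivation $\theta$ with $\theta f=1$ splits off the variable $f$. Park \cite{Park} has a related criterion, in terms of singularities, for GIT semistability of hypersurfaces.

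\section{Preliminary results}

\noindent Let $Z$ be a Fano variety with klt singularities. A \emph{divisorial valuation} on $Z$ is a valuation $u=c\cdot\ord_E$, where $c\in\DQ_{>0}$ and $E$ is a prime divisor over $Z$. We denote its log discrepancy by $A_Z(u)$. For an ample Cartier divisor $H$, the valuation $u$ filters each space $H^0(Z,lH)$, and we put
\begin{equation}\label{eq:S}
S(H;u)=\lim_{l\to\infty}\frac{\sum_a a\cdot\dim\gr_u^aH^0(Z,lH)}{l\cdot\dim H^0(Z,lH)}.
\end{equation}
The limit exists and is homogeneous in $H$; see \cite{BJ}. We set $\beta(u)=A_Z(u)-S(-K_Z;u)$. The definitions for log Fano pairs are analogous.

We say that $u$ \emph{comes from a $\DC^*$-action} if there is a $\DC^*$-action on $(Z,H)$ with the following property. After rescaling the weights, and shifting the weights on $H^0(Z,lH)$ by a fixed multiple of $l$, the value $u(h)$ is the least weight that occurs in $h$.

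\begin{theorem}[\cite{Fuj,Li,BX}]\label{thm:valuative}
A log Fano pair is $K$-semistable (respectively, $K$-stable) if and only if $\beta(u)\ge0$ (respectively, $\beta(u)>0$) for all divisorial valuations $u$. If it is $K$-polystable and $\beta(u)=0$, then $u$ comes from a $\DC^*$-action. It is $K$-stable if and only if it is $K$-polystable and its automorphism group is finite.
\end{theorem}

\begin{theorem}[\cite{LZ,Zhuang}]\label{thm:cover}
Let $X\to Z$ be a double cover of a smooth variety, branched in a divisor $B$, such that $(Z,\frac12B)$ is a log Fano pair. If this pair is $K$-polystable, then so is $X$.
\end{theorem}

\begin{theorem}[Iskovskikh, Mukai, Bayer--Kuznetsov--Macr\`i; see {\cite[\S1]{BKM}}]\label{thm:models}
Let $X$ be a factorial nodal prime Fano threefold of genus $g\le10$. Then one of the following holds.
\begin{enumerate}
\item[(a)] $X$ is a double cover of $\DP^3$ branched in a sextic ($g=2$), of a quadric threefold branched in a quartic section ($g=3$), or of the smooth quintic del Pezzo threefold branched in a quadric section ($g=6$).
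\item[(b)] $X$ is a complete intersection of hypersurfaces of degrees $d_1,\dots,d_s$ in the homogeneous space $Y=G/P$ given by the table.
\end{enumerate}
\[
\begin{array}{c|c|c|c}
g&Y&G&d_1,\dots,d_s\\ \hline
3&\DP^4&\mathrm{SL}_5&4\\
4&\DP^5&\mathrm{SL}_6&2,3\\
5&\DP^6&\mathrm{SL}_7&2,2,2\\
6&\Gr(2,5)\subset\DP^9&\mathrm{SL}_5&1,1,2\\
7&\mathrm{OGr}_+(5,10)\subset\DP^{15}&\mathrm{Spin}_{10}&1,1,1,1,1,1,1\\
8&\Gr(2,6)\subset\DP^{14}&\mathrm{SL}_6&1,1,1,1,1\\
9&\mathrm{LGr}(3,6)\subset\DP^{13}&\mathrm{Sp}_6&1,1,1\\
10&\mathrm{G}_2/P_2\subset\DP(\mathfrak g_2)&\mathrm{G}_2&1,1
\end{array}
\]
The double covers in (a) are canonical, and the embeddings in (b) are unique up to $\Aut(Y)$.
\end{theorem}

\noindent For each $Y$ in the table, $G$ surjects onto $\Aut^0(Y)$ by \cite{Dem}. Rational homogeneous spaces are K\"ahler--Einstein, hence $K$-polystable. The smooth quintic del Pezzo threefold is also $K$-polystable; see \cite{Book}.

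We call rational functions $\phi_1,\dots,\phi_k$ \emph{$u$-independent} if the value of $u$ on every nonzero polynomial in them is the least value of its monomials. If a nontrivial valuation with values in $\frac1b\DZ$ admits $\dim Z$ independent functions, then its residue field has transcendence degree $\dim Z-1$. It is then divisorial by \cite[Lemma 2.45]{KM}.

\begin{lemma}\label{lem:jacobian}
Let $u$ be a divisorial valuation on $Z$, and let $k=\dim Z$. Suppose that a form $\Omega$ generates the canonical sheaf at the center of $u$. For nonzero rational functions $\phi_1,\dots,\phi_k$, write $\dd\phi_1\wedge\dots\wedge\dd\phi_k=J\Omega$. Then
\[
u(J)\ge u(\phi_1)+\dots+u(\phi_k)-A_Z(u).
\]
Equality holds if the functions are $u$-independent.
\end{lemma}

\begin{proof}
We may take $u=\ord_E$. The form $\Omega$ has order $A_Z(E)-1$ along $E$, and $\bigwedge\dd\log\phi_i$ has at most a simple pole along $E$. This gives the inequality.

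If the $\phi_i$ are independent, replace them by $k$ multiplicatively independent Laurent monomials in them, the first of positive value and the others of value zero. This multiplies $\bigwedge\dd\log\phi_i$ by a nonzero integer. The last $k-1$ monomials restrict to a transcendence basis of $\DC(E)$, so the residue along $E$ is nonzero.
\end{proof}

\section{Geometry of nodal complete intersections}

\subsection{Basic properties}
Let $X$, $Y$ and $H$ be as in Theorem~\ref{thm:descent}, with no stability assumption on $Y$. Let $f_j\in H^0(Y,d_jH)$ be the equations of $X$. Put
\[
n=\dim X\ge3,\qquad N=\dim Y=n+s,\qquad D=d_1+\dots+d_s,
\]
and let $R_l=H^0(Y,lH)$ and $\bar R_l=H^0(X,lH)$. For $\alpha\in\DZ_{\ge0}^s$, write $|\alpha|=\sum\alpha_j$ and $\|\alpha\|=\sum d_j\alpha_j$.

Kodaira vanishing gives $H^i(Y,lH)=0$ for $0<i<N$ and all $l$. So the ring $R=\bigoplus R_l$ is Cohen--Macaulay, the $f_j$ form a regular sequence, and the quotient is $\bar R=\bigoplus\bar R_l$. In particular,
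\begin{equation}\label{eq:dim}
\dim R_l=\sum_\alpha\dim\bar R_{l-\|\alpha\|}.
\end{equation}
Moreover, $X$ is a Fano variety with terminal singularities, and $-K_X\sim H|_X$.

\subsection{Charts}
A \emph{chart} will consist of an affine open set $U\subset Y$ that meets $X$, a trivialization of $H$ on $U$, and functions $z_1,\dots,z_n,\gamma\in\MO(U)$. We use the trivialization to view sections as functions. In every chart, the form
\[
\Omega=\gamma^{-1}\,\dd f_1\wedge\dots\wedge\dd f_s\wedge\dd z_1\wedge\dots\wedge\dd z_n
\]
will generate the canonical sheaf of $U$. Let $\theta_j=\partial/\partial f_j$ be the partial derivatives of $\DC(Y)$ with respect to $(f,z)$. By Cramer's rule, the vector fields $\gamma\theta_j$ are regular on $U$. We use two kinds of charts.

A \emph{smooth chart} is any chart with $\gamma=1$. Thus $(f,z)$ are \'etale coordinates on $U$. Every smooth point of $X$ lies in a smooth chart, and no node does.

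Now let $p$ be a node of $X$. Choose $i_0$ such that the functions $y=(f_i)_{i\ne i_0}$ have independent differentials at $p$, and put $F=f_{i_0}$. There are coordinates $(y,\zeta_0,\dots,\zeta_n)$ centered at $p$ such that the functions $\gamma_k=\partial F/\partial\zeta_k$ satisfy
\begin{equation}\label{eq:morse}
(\gamma_0,\dots,\gamma_n)=(\zeta_0,\dots,\zeta_n)
\end{equation}
as ideals. Indeed, start from any coordinates $(y,\zeta')$ and put $\zeta_k=\partial F/\partial\zeta'_k$. Then $(y,\zeta)$ are coordinates because $p$ is a node. The ideal generated by the derivatives of $F$ along the fibers of $y$ does not depend on the choice of coordinates, which gives \eqref{eq:morse}.

For each node, fix these data on an affine neighborhood $U_p$ that contains no other node, and on which $(y,\zeta)$ is \'etale and \eqref{eq:morse} holds. The $k$-th \emph{nodal chart} at $p$ is given by $U=U_p$, $z=(\zeta_i)_{i\ne k}$ and $\gamma=\gamma_k$. In this chart,
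\begin{equation}\label{eq:theta}
\theta_{i_0}=\frac1{\gamma_k}\frac{\partial}{\partial\zeta_k},\qquad
\theta_i=\frac{\partial}{\partial y_i}-\frac{\partial F}{\partial y_i}\cdot\frac1{\gamma_k}\frac{\partial}{\partial\zeta_k}\quad(i\ne i_0).
\end{equation}

\begin{definition}
A divisorial valuation $u$ on $Y$ \emph{belongs} to a smooth chart if its center meets $U$. It belongs to the $k$-th nodal chart at $p$ if its center meets $U_p$ and $u(\gamma_k)=\min_iu(\zeta_i)$.
\end{definition}

\noindent In a nodal chart we have $A_Y(u)\ge\sum u(\zeta_i)$. Hence, in both cases,
\begin{equation}\label{eq:belong}
u(z_i)\ge u(\gamma)\ge0\qquad\text{and}\qquad u(\gamma)<A_Y(u).
\end{equation}

\subsection{Derivatives of sections}
Fix a nonzero $h\in R_l$ and an index $j$. In each chart, the function $\theta_jh$ defines a rational section $\sigma$ of $(l-d_j)H$. For a divisorial valuation $u$ on $Y$, put
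\[
\mu(u)=\min_i\frac{u(f_i)}{d_i},\qquad
\Delta(u)=u(h)+\sum_{i\ne j}u(f_i)+\mu(u).
\]
Note that $\mu(u)>0$ exactly when the center of $u$ is contained in $X$.

\begin{lemma}\label{lem:estimates}
\leavevmode
\begin{enumerate}
\item If $u$ belongs to a chart and $\mu(u)=0$, then $u(\sigma)\ge\Delta(u)-A_Y(u)$ and $u(\sigma)>-A_Y(u)$.
\item If $u$ belongs to two charts, with sections $\sigma$ and $\sigma'$, and $\mu(u)>0$, then $u(\sigma-\sigma')\ge\Delta(u)-A_Y(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have
\[
\dd h\wedge\bigwedge_{i\ne j}\dd f_i\wedge\dd z_1\wedge\dots\wedge\dd z_n=\pm\gamma\,\theta_jh\cdot\Omega.
\]
So Lemma~\ref{lem:jacobian} and \eqref{eq:belong} give the first inequality. The second one holds because $\gamma\theta_jh$ is regular.

(2) Since $u(f_j)\ge\mu(u)$, it is enough to prove that
\begin{equation}\label{eq:overlap}
u(\sigma-\sigma')\ge u(h)+\sum_{i=1}^su(f_i)-A_Y(u).
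\end{equation}
Suppose first that the center of $u$ is a node. Then both charts are nodal charts at this point, say with indices $k\ne k'$. By \eqref{eq:theta}, the difference $\sigma-\sigma'$ is a regular multiple of $J/(\gamma_k\gamma_{k'})$, where
\[
J=\gamma_{k'}\frac{\partial h}{\partial\zeta_k}-\gamma_k\frac{\partial h}{\partial\zeta_{k'}}.
\]
Up to sign, $J$ is the Jacobian of the functions $h$, $f_1,\dots,f_s$, $(\zeta_i)_{i\ne k,k'}$ with respect to $(y,\zeta)$. By Lemma~\ref{lem:jacobian},
\[
u(J)\ge u(h)+\sum_{i=1}^su(f_i)+(n-1)\min_iu(\zeta_i)-A_Y(u).
\]
We have $u(\gamma_k\gamma_{k'})=2\min_iu(\zeta_i)$ and $n-1\ge2$, so \eqref{eq:overlap} follows.

Suppose now that the center is not a node. The only common zero of the $\gamma_k$ on $X\cap U_p$ is $p$. Hence $u(\gamma)=0$ in both charts, and both give \'etale coordinates at the generic point of the center.

Let $\varepsilon$ be the unit that relates the two trivializations. Thus $h$ and $f_i$ become $\varepsilon^lh$ and $\varepsilon^{d_i}f_i$ in the second chart. Put $\vartheta=\varepsilon^{d_j}\theta'_j$, where $\theta_j'$ is the derivation of the second chart. In the first trivialization,
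\[
\sigma'=\vartheta h+l\,\frac{\vartheta\varepsilon}{\varepsilon}\,h,
\qquad \vartheta f_i\equiv\delta_{ij}\pmod{f_i}.
\]
So $\sigma-\sigma'$ is a combination, with regular coefficients, of the functions $h$, $f_i\,\partial h/\partial f_i$ and $\partial h/\partial z_i$. Each of them satisfies the bound in \eqref{eq:overlap}. To see this, apply Lemma~\ref{lem:jacobian} to $(f,z)$, and to $(f,z)$ with one entry replaced by $h$.
\end{proof}

\begin{lemma}\label{lem:derivative}
There exists $h_j\in R_{l-d_j}$ such that
\[
u(h_j-\theta_jh)\ge\Delta(u)-A_Y(u)
\]
for every chart and every divisorial valuation $u$ that belongs to it.
\end{lemma}

\begin{proof}
Put $\kappa=d_1\cdots d_s$, and let $\mathfrak q$ be the ideal sheaf generated by the sections $f_i^{\kappa/d_i}$. Choose a log resolution $\pi\colon\widetilde Y\to Y$ of $\mathfrak q$ and of the divisor of $hf_1\cdots f_s$. We also require that the ideals \eqref{eq:morse} become invertible over the sets $U_p$. Write $\mathfrak q\MO_{\widetilde Y}=\MO(-M)$, and put
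\[
\Delta=\pi^*\mathrm{div}\Big(h\prod_{i\ne j}f_i\Big)+\frac1\kappa M.
\]
The value of a valuation $u$ on this divisor is the number $\Delta(u)$. For a small rational $\epsilon>0$, put
\[
\mathcal K=\MO_{\widetilde Y}\big((l-d_j)\pi^*H+K_{\widetilde Y/Y}-\lfloor(1-\epsilon)\Delta\rfloor\big).
\]
The divisor $\kappa\pi^*H-M$ is base point free. Hence the divisor
\[
\pi^*\big((l-d_j)H-K_Y\big)-(1-\epsilon)\Delta\sim_\DQ(1-\epsilon)\Big(\pi^*H-\frac1\kappa M\Big)+\epsilon(l-d_j+1+D)\pi^*H
\]
is nef and big. The Kawamata--Viehweg vanishing theorem gives $H^1(\widetilde Y,\mathcal K)=0$.

A rational section $\tau$ of $(l-d_j)H$ lies in $\mathcal K$ over an open set if and only if every prime divisor $E$ meeting this set satisfies
\begin{equation}\label{eq:K}
\ord_E(\tau)\ge\Delta(\ord_E)-A_Y(E),\quad\text{with strict inequality if }\Delta(\ord_E)=0.
\end{equation}
Such a section satisfies $u(\tau)\ge\Delta(u)-A_Y(u)$ for every divisorial valuation $u$ centered in the open set. Indeed, let $E$ run over the components of the normal crossing divisor $\mathrm{Supp}(\Delta)\cup\mathrm{Exc}(\pi)$. Then $\tau$ has no other poles, and
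\[
\Delta(u)=\sum_E u(E)\Delta(\ord_E),\qquad A_Y(u)\ge\sum_E u(E)A_Y(E).
\]

To each chart we attach an open subset of $\widetilde Y$, together with the section $\sigma=\theta_jh$. For a smooth chart the subset is $\pi^{-1}(U)$. For a nodal chart it is the part of $\pi^{-1}(U_p)$ where $\gamma_k$ generates the ideal \eqref{eq:morse}. A valuation belongs to a chart exactly when it is centered in the attached subset. We add the open set $\pi^{-1}(Y\setminus X)$ with the section $\sigma=0$, and obtain an open cover of $\widetilde Y$.

By Lemma~\ref{lem:estimates}, the differences $\sigma-\sigma'$ satisfy \eqref{eq:K} on the overlaps. So they form a \v Cech cocycle with values in $\mathcal K$, and this cocycle is a coboundary. Hence there is a rational section $h_j$ of $(l-d_j)H$ such that $h_j-\sigma$ lies in $\mathcal K$ over each member of the cover.

It remains to check that $h_j$ is regular. By \eqref{eq:K}, local sections of $\mathcal K$ have no poles along prime divisors of $Y$. The generic point of such a divisor lies in $Y\setminus X$ or in a smooth chart, and there $\sigma$ is regular. Thus $h_j\in R_{l-d_j}$.
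\end{proof}

\subsection{Extension of valuations}\label{sec:extension}
Let $v=\ord_E$ for a prime divisor $E$ over $X$, and put $A=A_X(v)$. If the center of $v$ is not a node, choose any smooth chart that meets the center. If the center is a node $p$, choose a nodal chart at $p$ for which $v(\gamma_k|_X)$ is minimal. In the second case $v(\gamma)=v(\mathfrak m_p)$, and the blowup of $p$ shows that $A\ge(n-1)v(\mathfrak m_p)$. So in both cases
\begin{equation}\label{eq:gamma}
2v(\gamma)\le A.
\end{equation}

Taylor expansion along $X$ gives an injective homomorphism
\[
\MO(U)[\gamma^{-1}]\to\DC(X)[[f_1,\dots,f_s]],\qquad
\phi\mapsto\sum_\alpha\phi_\alpha f^\alpha,\qquad
\phi_\alpha=\frac{(\theta^\alpha\phi)|_X}{\alpha!}.
\]
It transforms $\theta_j$ into $\partial/\partial f_j$. For a rational number $t\ge A$, put
\[
w_t\Big(\sum_\alpha\phi_\alpha f^\alpha\Big)=\inf_\alpha\big\{v(\phi_\alpha)+t\|\alpha\|\big\}.
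\]
The series with $w_t>-\infty$ form a ring that is closed under the operators $\partial/\partial f_j$. For a nonzero element $\phi$ of this ring the infimum is attained, since the values are discrete. The terms that attain it give an initial form
\[
\ini(\phi)\in\big(\gr_v\DC(X)\big)[[f_1,\dots,f_s]].
\]
The ring on the right is a domain, so $w_t$ is a valuation.

Let $\phi\in\MO(U)$ and $\alpha\ne0$. Since the $\gamma\theta_j$ are regular, induction gives $\theta^\alpha\phi\in\gamma^{1-2|\alpha|}\MO(U)$. By \eqref{eq:gamma},
\begin{equation}\label{eq:tail}
v(\phi_\alpha)+t\|\alpha\|\ge v(\gamma)+|\alpha|\big(t-2v(\gamma)\big)\ge v(\gamma).
\end{equation}
Thus $w_t$ is nonnegative on $\MO(U)$ and defines a valuation of $\DC(Y)$, with $w_t(f_j)=d_jt$. The middle term of \eqref{eq:tail} is positive, so $w_t$ and $v$ have the same center.

\begin{lemma}\label{lem:A}
The valuation $w_t$ is divisorial and belongs to the chosen chart. Moreover, $A_Y(w_t)=A+Dt$.
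\end{lemma}

\begin{proof}
By \eqref{eq:tail} we have $w_t(\gamma)=v(\gamma)$. In the nodal case we also have $w_t(\zeta_i)\ge v(\gamma)$ for all $i$. This is the condition for belonging to the chart.

The field $\DC(X)$ is finite over $\DC(z)$, so there are $v$-independent functions $\phi_1,\dots,\phi_n\in\DC(z)$. We view $\DC(z)$ also as a subfield of $\DC(Y)$. It is killed by the $\theta_j$, so $w_t$ and $v$ agree on it. By the definition of $w_t$, the functions $\phi_1,\dots,\phi_n,f_1,\dots,f_s$ are $w_t$-independent. Hence $w_t$ is divisorial.

Let $J\in\DC(z)$ be the Jacobian of $\phi$ with respect to $z$. By adjunction, the form $\gamma^{-1}\dd z_1\wedge\dots\wedge\dd z_n$ generates the canonical sheaf of $X\cap U$. Lemma~\ref{lem:jacobian}, applied on $X$ and on $Y$, gives
\[
A=\sum v(\phi_i)-v(\gamma J),\qquad
A_Y(w_t)=\sum v(\phi_i)+Dt-w_t(\gamma J).
\]
Since $w_t(\gamma J)=v(\gamma J)$, the formula follows.
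\end{proof}

\noindent Using the trivialization of $H$, we regard $\gr_v\bar R_l$ as a subspace of $\gr_v\DC(X)$. Likewise, we regard $\gr_{w_t}R_l$ as the span of the initial forms of the elements of $R_l$.

\begin{lemma}\label{lem:split}
If $t>A$, then
\[
\gr_{w_t}R_l=\bigoplus_\alpha\big(\gr_v\bar R_{l-\|\alpha\|}\big)f^\alpha
\qquad\text{for every }l.
\]
\end{lemma}

\begin{proof}
Take a nonzero $h\in R_l$, and let $h_j\in R_{l-d_j}$ be given by Lemma~\ref{lem:derivative}. We have $\mu(w_t)=t$. So Lemma~\ref{lem:A} gives
\[
w_t(h_j-\theta_jh)\ge w_t(h)+(D-d_j)t+t-(A+Dt)>w_t(h)-d_jt.
\]
Suppose that $\partial\,\ini(h)/\partial f_j\ne0$. Then this derivative is the initial form of $\theta_jh$, and its value is $w_t(h)-d_jt$. By the displayed inequality, it equals $\ini(h_j)$. Thus $\partial/\partial f_j$ maps $\gr_{w_t}R_l$ into $\gr_{w_t}R_{l-d_j}$.

The constant term of $\ini(h)$ is either zero or the initial form of $h|_X$, so it lies in $\gr_v\bar R_l$. Applying this to the iterated derivatives of $\ini(h)$, we see that the coefficient of $f^\alpha$ lies in $\gr_v\bar R_{l-\|\alpha\|}$. So the left side of the required equality is contained in the right side. The two sides have the same dimension by \eqref{eq:dim}.
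\end{proof}

\begin{theorem}\label{thm:extension}
The divisorial valuation $w=w_A$ satisfies $w(f_j)=d_jA$ and $A_Y(w)=(1+D)A$. Moreover,
\begin{equation}\label{eq:Sformula}
(N+1)S(H;w)=(n+1)S(H|_X;v)+sA.
\end{equation}
Consequently,
\[
\beta(w)=\frac{(n+1)(1+D)}{N+1}\,\beta(v).
\]
\end{theorem}

\begin{proof}
Let $t>A$. Put $P(x)=\sum_l\dim R_l\cdot x^l$, and let $Q(x)$ be the generating function of the numerators in \eqref{eq:S} for $w_t$. Define $\bar P$ and $\bar Q$ in the same way for $\bar R$ and $v$. Lemma~\ref{lem:split} gives
\[
\frac{Q(x)}{P(x)}=\frac{\bar Q(x)}{\bar P(x)}+\sum_{j=1}^s\frac{d_jt\,x^{d_j}}{1-x^{d_j}}.
\]
The coefficients of $P$ and $Q$ are asymptotic to $cl^N$ and $cS(H;w_t)l^{N+1}$ for some $c>0$. The same holds on $X$ with $n$ in place of $N$. Multiplying by $1-x$ and letting $x\to1^-$, we get
\begin{equation}\label{eq:St}
(N+1)S(H;w_t)=(n+1)S(H|_X;v)+st.
\end{equation}

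Take a nonzero $h\in R_l$. For $t>A$, Lemma~\ref{lem:split} shows that $w_t(h)$ is attained at some $\alpha$ with $\|\alpha\|\le l$. There are finitely many such $\alpha$, so the same holds for $t=A$. Hence
\[
0\le w_t(h)-w_A(h)\le l(t-A),
\]
and $S(H;w_t)\to S(H;w)$ as $t\to A$. So \eqref{eq:St} gives \eqref{eq:Sformula}. The last assertion follows from the equalities $\beta(w)=(1+D)\big(A-S(H;w)\big)$ and $\beta(v)=A-S(H|_X;v)$.
\end{proof}

\noindent Theorem~\ref{thm:descent} follows from Theorems~\ref{thm:extension} and~\ref{thm:valuative}. It implies Corollary~\ref{cor:main}(3), because a product of $K$-semistable Fano varieties is $K$-semistable \cite{ZhProd}.

\begin{remark}\label{rem:sharp}
Consider the half-anticanonical divisor
\[
X=\big\{y_0(x_0x_3-x_1^2)+y_1(x_1x_3-x_2^2)=0\big\}\subset\DP^1\times\DP^3.
\]
It is the blowup of $\DP^3$ along a cuspidal quartic curve, and its only singular point has type $A_2$. Let $\DC^*$ act with weights $(4,-4)$ on $y$ and $(-9,-1,3,7)$ on $x$. The equation has weight $2$, so the total weight of $\bar R_l$ is $-2\dim R_{l-1}$. The average weight is therefore $-l/2+O(1)$. The natural linearization of $-K_X$ shifts it by $2l$, so the Futaki invariant is nonzero. Thus $X$ is $K$-unstable, although $\DP^1\times\DP^3$ is $K$-polystable.
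\end{remark}

\section{Proof of the Main Theorem}

\noindent We begin with the double covers. Here a standard interpolation argument is enough; compare \cite{Der,Hyp}. Note that on a factorial prime Fano threefold the anticanonical degree of every surface is divisible by $2g-2$.

\begin{lemma}\label{lem:double}
The threefolds in Theorem~\ref{thm:models}(a) are $K$-stable.
\end{lemma}

\begin{proof}
Let $X\to Z$ be the double cover, and let $B$ be its branch divisor. If $Z$ were a singular quadric, it would contain a plane. The preimage of this plane would have degree $2$, which is not divisible by $4$. So in all three cases $Z$ is smooth and $K$-polystable.

We have $B\sim_\DQ-cK_Z$ with $c\in\{\frac32,\frac43,1\}$. The surface $B$ is nodal, so $(Z,B)$ is purely log terminal. For a divisorial valuation $u$ on $Z$, put $S=S(-K_Z;u)$. The $\beta$-invariant of $u$ for the pair $(Z,\frac12B)$ equals
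\[
\frac12\big(A_Z(u)-u(B)\big)+\frac12\big(A_Z(u)-S\big)+\frac{c-1}2S.
\]
All three terms are nonnegative. The first one vanishes only for multiples of $\ord_B$. For $u=\ord_B$ we have $A_Z(u)-S=1-\frac1{4c}>0$.

Hence $(Z,\frac12B)$ is $K$-stable, and $X$ is $K$-polystable by Theorem~\ref{thm:cover}. The cover is canonical and $\Aut(Z,B)$ is finite, so $\Aut(X)$ is finite. Thus $X$ is $K$-stable.
\end{proof}

\noindent From now on, $Y=G/P$ is a projective space or one of the spaces in the table, and $X\subset Y$ is a nodal complete intersection as in Section 3. By Theorem~\ref{thm:descent}, the variety $X$ is $K$-semistable.

Let $\lambda$ be a nontrivial one-parameter subgroup of $G$, and let $-m<0$ be its least weight on $R_1$. The associated valuation $w_\lambda$ is given on $R_l$ by
\[
w_\lambda(h)=lm+(\text{the least weight occurring in }h).
\]
Since $G$ is semisimple, the total weight of $R_l$ is zero. So $S(H;w_\lambda)=m$.

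\begin{definition}
We say that $\lambda$ is \emph{adapted} to $X$ if all weights occurring in $f_1,\dots,f_s$ are nonnegative. Equivalently, $w_\lambda(f_j)\ge d_jm$ for all $j$.
\end{definition}

\begin{lemma}\label{lem:adapted}
If $X$ is not $K$-stable, then there is an adapted one-parameter subgroup.
\end{lemma}

\begin{proof}
Choose $v$ with $\beta(v)=0$, and let $w$ be given by Theorem~\ref{thm:extension}. Then $\beta(w)=0$, so $w(f_j)=d_jS(H;w)$. Since $Y$ is $K$-polystable, $w$ comes from a $\DC^*$-action. A multiple of this action lifts to $G$, so $w$ is proportional to some $w_\lambda$. Then $w_\lambda(f_j)=d_jm$.
\end{proof}

\begin{lemma}\label{lem:projective}
If $Y=\DP^N$ and all $d_j\ge2$, then there is no adapted one-parameter subgroup.
\end{lemma}

\begin{proof}
Suppose that $\lambda$ is adapted. Choose coordinates $x_0,\dots,x_N$ that are eigenvectors, and put $e_a=w_\lambda(x_a)\ge0$. We may assume that $e_0=0$. We have
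\[
e_1+\dots+e_N=(N+1)m=(1+D)m.
\]
The point $p=[1:0:\dots:0]$ lies on $X$. We work in the affine chart $x_0=1$.

Suppose that $p$ is a node. Then some nontrivial linear combination $F=\sum c_jf_j$ satisfies $\dd F(p)=0$. Choose $k$ with $c_k\ne0$ and with $d_k$ minimal, so that $w_\lambda(F)\ge d_km$. The differentials $\dd f_i(p)$ with $i\ne k$ are independent, and the Hessian of $F$ is nondegenerate on their common kernel. Hence the matrix
\[
\begin{pmatrix}\mathrm{Hess}_pF&B^{T}\\ B&0\end{pmatrix},
\qquad B=\Big(\frac{\partial f_i}{\partial x_a}(p)\Big)_{i\ne k,\ 1\le a\le N},
\]
is invertible. A nonzero entry of $B$ in position $(i,a)$ gives $e_a\ge d_im$. A nonzero entry of the Hessian in position $(a,b)$ gives $e_a+e_b\ge d_km$.

A nonzero term of the determinant uses each $f_i$ with $i\ne k$ twice, and it uses $n+1$ entries of the Hessian. Adding the corresponding inequalities, we get
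\[
2(1+D)m\ge2(D-d_k)m+(n+1)d_km\ge2(D+d_k)m.
\]
This contradicts $d_k\ge2$.

So $p$ is a smooth point. After renumbering the coordinates, we have $\frac{\partial f_j}{\partial x_{n+j}}(p)\ne0$ for all $j$. Then $e_{n+j}\ge d_jm$, and so $e_1+\dots+e_n\le m$. If $e_1,\dots,e_n$ are all smaller than $m$, then $X$ contains the $n$-dimensional linear space $\{x_{n+1}=\dots=x_N=0\}$, which is absurd.

We may therefore assume that $e_1=\dots=e_{n-1}=0$ and $e_n=m$. Then $X$ contains $\Pi=\{x_n=\dots=x_N=0\}\cong\DP^{n-1}$. Since $d_j\ge2$, the derivatives $\partial f_j/\partial x_a$ vanish on $\Pi$ for all $a\le n$. So $X$ is singular at all zeros on $\Pi$ of the form $\det(\partial f_j/\partial x_{n+i})$, which has degree $D-s>0$. This zero set has dimension at least $n-2\ge1$, which contradicts the assumption that $X$ is nodal.
\end{proof}

\noindent Lemmas~\ref{lem:adapted} and~\ref{lem:projective} prove Corollary~\ref{cor:main}(1). Now let $X$ be a nodal threefold of one of the types in the table, with $6\le g\le10$.

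\begin{lemma}\label{lem:mukai}
If $g\le8$ and $X$ contains no plane, then there is no adapted one-parameter subgroup. If $g\in\{9,10\}$ and $X$ is factorial and prime, then such a subgroup exists if and only if $X$ is parabolic.
\end{lemma}

\begin{proof}
Let $\lambda$ be adapted. Choose a maximal torus and a Borel subgroup for which $\lambda$ is dominant. Put $V=R_1^\vee$, and let $V_{>0}$ be the sum of its weight spaces of positive weight.

Since $\lambda$ is adapted, every $f_j$ vanishes on $Y\cap\DP(V_{>0})$. This set is invariant under the Borel subgroup. So $X$ contains the Schubert variety attached to any extremal weight $\chi$ of $V$ with $\langle\chi,\lambda\rangle>0$.

In the standard coordinates, the two-dimensional Schubert varieties are as follows. Here $\rho_1$ and $\rho_2$ are the short and the long simple roots of $\mathrm G_2$.
\[
\begin{array}{c|c|c|c}
g&\text{dominant }\lambda&\langle\chi,\lambda\rangle&\text{surface}\\ \hline
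6,\,8&l_1\ge l_2\ge\cdots,\ \sum l_i=0&l_1+l_4\ \text{ and }\ l_2+l_3&\text{planes}\\
7&l_1\ge l_2\ge l_3\ge l_4\ge|l_5|&\frac12(l_1+l_2-l_3+l_4-l_5)&\text{plane}\\
9&l_1\ge l_2\ge l_3\ge0&l_1-l_2+l_3&\text{quadric cone}\\
10&\langle\rho_1,\lambda\rangle\ge0,\ \langle\rho_2,\lambda\rangle\ge0&\langle\rho_2,\lambda\rangle&\text{cubic cone}
\end{array}
\]
By our assumptions, $X$ contains none of these surfaces. So the numbers in the third column are nonpositive.

For $g=6$ or $8$ this gives $l_1+l_2+l_3+l_4\le0$, which forces $\lambda$ to be trivial. For $g=7$ it gives $l_1\le0$, and again $\lambda$ is trivial.

For $g=9$ we find that $\lambda$ is a multiple of $(1,1,0)$. Let $P\subset W$ be the plane on which it has positive weight. The part of $\Lambda^3W$ of nonnegative weight is $P\wedge P^\perp\wedge W$.

For $g=10$ we find that $\langle\rho_2,\lambda\rangle=0$. The part of $\mathfrak g_2$ of nonnegative weight is then $\mathfrak b\oplus\mathfrak g_{-\rho_2}$.

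In the last two cases, a conjugate of this subgroup is adapted exactly when $X$ is parabolic.
\end{proof}

\noindent This completes the proof of Corollary~\ref{cor:main}, and it proves the Main Theorem for the threefolds that are not parabolic.

Let $X$ be factorial, prime and parabolic, and let $\lambda$ be the adapted subgroup found above. We normalize it by $\lambda=(1,1,0)$ if $g=9$, and by $\langle\rho_1,\lambda\rangle=1$ if $g=10$. The center of $w_\lambda$ is the line $\ell\subset X$ given by the top weight space of $V$.

On the big cell $\mathbb A^N\subset Y$, the valuation $w_\lambda$ is monomial in the root coordinates. Their weights are the numbers $l_i+l_j$ with $i\le j$ if $g=9$. If $g=10$, they are the values of $\lambda$ on the roots
\[
\rho_2,\quad \rho_1+\rho_2,\quad 2\rho_1+\rho_2,\quad 3\rho_1+\rho_2,\quad 3\rho_1+2\rho_2.
\]
So we have coordinates $z_1,z_2,z_3,\xi_1,\dots,\xi_s$ with the following weights.
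\[
\begin{array}{c|c|c|c}
g&m&z_1,z_2,z_3&\xi_1,\dots,\xi_s\\ \hline
9&2&0,1,1&2,2,2\\
10&3&0,1,2&3,3
\end{array}
\]
In both cases $\ell$ is the closure of the $z_1$-axis.

\begin{lemma}\label{lem:line}
The line $\ell$ contains a node of $X$. Moreover, there is a divisorial valuation $v$ on $X$ with center $\ell$ and $\beta(v)=0$.
\end{lemma}

\begin{proof}
The action of $\lambda$ splits the normal bundle of $\ell$ in $Y$ as $\mathcal N'\oplus\mathcal N''$. Here $\mathcal N'$ corresponds to $z_2,z_3$, and $\mathcal N''$ corresponds to the $\xi_i$. Both summands are globally generated, because $Y$ is homogeneous.

Since $w_\lambda(f_j)\ge m$, the differentials $\dd f_j$ vanish on $\mathcal N'$. If $X$ were smooth along $\ell$, then $\mathcal N'$ would be the normal bundle of $\ell$ in $X$. That bundle has degree $-K_X\cdot\ell-2=-1$, so it is not globally generated. Hence $\ell$ contains a node.

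Write
\[
f_j=\sum_ic_{ji}\,\xi_i+\psi_j(z),
\]
where the $c_{ji}$ are polynomials and all monomials of $\psi_j$ have weight at least $m$. The threefold $X$ is smooth at the generic point of $\ell$, so the matrix $(c_{ji})$ is invertible there. Thus $z_1,z_2,z_3$ give a smooth chart that meets $\ell$.

Let $v$ be the monomial valuation on $X$ along $\ell$ for which $z_2$ and $z_3$ have the weights in the table. Then $A_X(v)=m$. Let $w$ be its extension from Theorem~\ref{thm:extension}, constructed in this chart.

We have $w(f_j)=m$ and $w(z_i)=w_\lambda(z_i)$. Solving the equations above for the $\xi_i$, we get $w(\xi_i)\ge m$. Hence $w\ge w_\lambda$ on $\DC[z,\xi]$, and so $S(H;w)\ge m=A_X(v)$. By \eqref{eq:Sformula}, this gives $\beta(v)\le0$. Equality holds because $X$ is $K$-semistable.
\end{proof}

\begin{lemma}\label{lem:notpoly}
The threefold $X$ is not $K$-polystable.
\end{lemma}

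\begin{proof}
Suppose that it is. By Theorem~\ref{thm:valuative}, the valuation $v$ of Lemma~\ref{lem:line} comes from a $\DC^*$-action on $X$. So $\bar R$ has a second grading, by nonnegative weights, and the part of positive weight is the ideal of $\ell$. The part of weight zero is therefore $\DC[x_0,x_1]$ for two linear forms $x_0,x_1$. We choose them so that $x_1$ vanishes at a node $p\in\ell$.

Let $C$ be the coordinate ring of the affine variety $X\setminus\{x_0=0\}$. It is graded by weights, and $C_0=\DC[a]$ for $a=x_1/x_0$. The space $\mathfrak m_p/\mathfrak m_p^2$ has a homogeneous basis $a,b,c_1,c_2$, in which only $a$ has weight zero.

The equation $q$ of the tangent cone at $p$ is a nondegenerate quadratic form, homogeneous of some weight $k>0$. It pairs the variables of weight $e$ with those of weight $k-e$. So we may assume that
\[
q=ab+q'(c_1,c_2),
\]
where $b$ has weight $k$, the weights of $c_1$ and $c_2$ lie strictly between $0$ and $k$, and $q'$ is nondegenerate.

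Since $X$ is factorial and prime, its hyperplane section $\{x_1=0\}$ is integral. So $C/(a)$ is a positively graded domain of dimension two, minimally generated by $b,c_1,c_2$. Thus
\[
C/(a)=\DC[b,c_1,c_2]/(F)
\]
for an irreducible weighted homogeneous polynomial $F$ with no linear terms. The form $q'$ vanishes on the tangent cone of this surface, so it is proportional to the quadratic part of $F$, and this part is nonzero. Hence $F$ has weight $k$, and it does not involve $b$.

It follows that $F(c_1,c_2)=0$ is an irreducible weighted homogeneous plane curve with a node at the origin. But such a curve is the closure of a single $\DC^*$-orbit, so it has only one branch at the origin. This is a contradiction.
\end{proof}

\noindent The Main Theorem follows from Theorems~\ref{thm:descent} and~\ref{thm:models} and Lemmas~\ref{lem:double}--\ref{lem:notpoly}.

\end{document}
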